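# Exact-weight hypercliques and the log n barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a data structure for sums of products of $h$ functions, each of which ignores one block of the variables. Its savings decay only quasi-polynomially in $h$, so it remains useful when $h$ is far larger than the logarithm of the number of variables. We derive three results.

1. Exact-weight $(h+1)$-cliques in $h$-uniform hypergraphs can be found deterministically in time $\tilde O(n^{h+1-\varepsilon_h})$, where $\varepsilon_h=h^{-O(\log h)}$.
2. $\mathsf{NEXP}$ does not have quasi-polynomial-size $\mathsf{ACC}^0\circ\mathsf{SYM}\circ\mathsf{ACC}^0$ circuits. In particular, $\mathsf{NEXP}\not\subseteq\mathsf{SYM}^+$.
3. A function in $\mathsf{E}^{\mathsf{NP}}$ requires $N^{1-o(1)}$ bits of randomized number-on-forehead communication, infinitely often, for any polylogarithmic number of players.

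## 1. Introduction

Abboud and Lewi [AL13] study the problem of finding a copy of a fixed pattern with a prescribed total weight, and ask when the simple algorithms for it can be beaten. For cliques the simple algorithm is exhaustive search. The hypergraph version of the problem captures Max-$k$-SAT and low-degree polynomial equations over the Boolean cube. In all these problems the variables fall into blocks, and every constraint ignores some block.

### 1.1 Previous results

**Graphs.** Alman and Vassilevska Williams [AV26] solved Exact Triangle in truly subcubic time, refuting the 3SUM and APSP hypotheses. Their main tool computes selected entries of a thin matrix product. Chan, Itakura, Ma and Yu [CIMY26a] then refuted the $k$-SUM conjecture for all odd $k$.

**Hypergraphs of fixed uniformity.** The hyperclique hypothesis was refuted by Fischer [F26], by Alman, Li, Pant, Pratt and Williams [ALPPW26], and, for uniformity 3, by Chan, Itakura, Ma and Yu [CIMY26b]. For fixed $k>h$, these works count unweighted $k$-cliques in $h$-uniform hypergraphs in time $n^{k-\Omega(1)}$. The reduction of [ABDN18], which doubles the uniformity, then handles weights when $k>2h$. The recent refutation of the Exponential Time Hypothesis (see [O26b]) also concerns constraints of fixed width.

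**Growing uniformity.** Several old problems stall when the number of blocks reaches the logarithm of the number of variables.

- The number-on-forehead (NOF) lower bounds of Babai, Nisan and Szegedy [BNS92] decay exponentially in the number of players. They give nothing for $\log n$ players.
- For a symmetric gate on top of AND gates, exponential lower bounds are known when the ANDs have fan-in a small constant times $\log n$ [HG91]. For larger fan-in the known bound is $n^{\Omega(\log n)}$ [RW93]. This does not reach the class $\mathsf{SYM}^+$ of such circuits with quasi-polynomial size and polylogarithmic bottom fan-in, which contains $\mathsf{ACC}^0$ [BT94].
- Williams proved $\mathsf{NEXP}\not\subseteq\mathsf{ACC}^0$ [W14] and allowed a bottom layer of symmetric or threshold gates [W18]. Later work allowed a majority gate [CR20] or a sparse symmetric gate [VyW20] at the top, with hard functions in nondeterministic quasi-polynomial time.

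To our knowledge, it was open whether $\mathsf{NEXP}$ or $\mathsf{E}^{\mathsf{NP}}$ is contained in $\mathsf{SYM}^+$. We also know of no polynomial NOF lower bound with more than $\log n$ players for a function in $\mathsf{E}^{\mathsf{NP}}$.

### 1.2 New results

Logarithms are to base 2. Throughout,
$$\varepsilon_k=2^{-c\lceil\log k\rceil^2}=k^{-O(\log k)},$$
where $c$ is a sufficiently large absolute integer constant. A function *ignores* a set of variables if it does not depend on them.

**Theorem 1 (counting).** Let $2\le k\le n$, and let $f_1,\dots,f_k$ map $\{0,1\}^n$ to a commutative ring. Suppose each $f_i$ ignores a given set of at least $s$ variables. Then $\sum_x\prod_i f_i(x)$ can be computed deterministically with $2^{n-\varepsilon_k s}\,\mathrm{poly}(n)$ bit operations, ring operations and evaluations of the $f_i$. The polynomial does not depend on $k$.

For $s=\lfloor n/k\rfloor$, this saves a factor $2^{n^{\Omega(1)}}$ for $k$ as large as $2^{\Omega(\sqrt{\log n})}$.

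**Theorem 2 (weights).** Fix $h\ge2$. Let all weights be integers in $[-W,W]$, and let $\tilde O$ hide factors $\mathrm{polylog}(nW)$. The following bounds hold deterministically.

- (a) Let $H$ be a fixed hypergraph with $k>h$ vertices and edges of size at most $h$. A copy of $H$ of a given weight, or of minimum weight, in an $n$-vertex hypergraph can be found in time $\tilde O(n^{k-\varepsilon_h\lfloor k/(h+1)\rfloor})$.
- (b) Let $H$ be a fixed graph of treewidth $h$. A minimum-weight copy of $H$ in an $n$-vertex graph can be found in time $\tilde O(n^{h+1-\varepsilon_h})$.

Part (a) includes the basic case $k=h+1$. Part (b) improves the color-coding exponent $h+1$ [AYZ95] for every pattern of treewidth at least two. For $h=2$, both parts follow from [AV26], with better constants.

An $\mathsf{ACC}^0\circ\mathsf{SYM}\circ\mathsf{ACC}^0$ circuit is an $\mathsf{ACC}^0$ circuit whose inputs are arbitrary symmetric gates, whose inputs are in turn $\mathsf{ACC}^0$ circuits. Thus one full layer of symmetric gates may be placed at any depth.

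**Theorem 3 (circuits).** For fixed depth and modulus, satisfiability of quasi-polynomial-size $\mathsf{ACC}^0\circ\mathsf{SYM}\circ\mathsf{ACC}^0$ circuits with $n$ inputs can be decided deterministically in time $2^{n-\log^2 n}\,\mathrm{poly}(n)$. Neither $\mathsf{NEXP}$ nor $\mathsf{E}^{\mathsf{NP}}$ has such circuits. In particular, neither is contained in $\mathsf{SYM}^+$.

**Theorem 4 (communication).** There are a language $f\in\mathsf{E}^{\mathsf{NP}}$ and constants $c_0,c_1>0$ such that the following holds for infinitely many $N$. Let $2\le k\le 2^{c_0\sqrt{\log N}}$, and partition the $N$ input bits arbitrarily into $k$ parts of size at least $\lfloor N/k\rfloor$. Then every public-coin $k$-party NOF protocol that computes $f$ with error at most $1/3$ communicates at least
$$\frac{N}{k^{c_1\log k}\,\log N}$$
bits.

The hard functions in Theorems 3 and 4 are explicit only in the sense of exponential time, and we prove nothing for functions in $\mathsf P$. We also do not settle 4-SUM.

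### 1.3 The method

All four theorems follow from one data structure, Theorem 5. It extends the data structure of [AV26] from two factors to $h$ factors, by a different construction that uses no fast matrix multiplication. It alternates two steps.

The *merging step* uses the identity behind Winograd's inner-product trick [Win68]:
$$\sum_\nu U_\nu V_\nu=\Big(\sum_\nu U_\nu\Big)\Big(\sum_\nu V_\nu\Big)-\sum_{\nu\ne\mu}U_\nu V_\mu .$$
Suppose different summands have their variables permuted in sufficiently different ways. Then the factors of a cross term $U_\nu V_\mu$ can be paired so that each pair ignores many common variables. This halves the number of factors, so only $\lceil\log h\rceil$ merging steps are needed.

The *averaging step* supplies the permutations. A function equals its sum over a group orbit minus its nontrivial translates. The orbit sum is invariant, so it has a small table, and the translates have their variables permuted. This step was inspired by the separation lemma for tensors with a shared leg in [O26a], although its mechanism is different.

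## 2. The data structure

Fix a commutative ring and disjoint sets $S_1,\dots,S_h$, called *blocks*, among $m$ Boolean variables. A *term* is a product $f_1\cdots f_h$ of ring-valued functions on $\{0,1\}^m$ in which $f_i$ ignores $S_i$. The factors are given by evaluation oracles.

We work on a random-access machine. A *step* consists of $\mathrm{poly}(m)$ bit operations, ring operations and factor evaluations, for an absolute polynomial.

**Theorem 5.** There is an absolute constant $C$ with the following property. Let $h,\lambda\ge2$ and $r$ be integers, put $L=\lceil\log h\rceil$, and suppose that
$$r\ge CL^2\log\lambda,\qquad |S_i|\ge\lambda^{CL^2}r\quad\text{for all }i.$$
Let $F$ be a sum of at most $2^{\lambda r}$ terms. After $2^{m-\lambda r}$ steps of deterministic preprocessing, any value $F(x)$ can be computed in $2^{2r}$ steps. Queries make no factor evaluations.

### 2.1 Parameters

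Set
$$R=2^r,\qquad a=(\lambda+4)r,\qquad B_i=\lambda(4\lambda+16)^i,\qquad b=rB_L,\qquad J=\sum_{i<L}(B_i+1),$$
$$u=\lfloor r/L\rfloor-2,\qquad \beta=b/u,\qquad d=\lceil u/\beta\rceil,\qquad s_i=2b\,(2\beta^2)^{L-i}.$$
Note that $4aB_i=rB_{i+1}$. For $C$ large we have $r/(2L)\le u\le r$, so
$$48\le B_L\le\beta\le 2LB_L=\lambda^{O(L)}.$$
The hypotheses of the theorem therefore give, again for $C$ large,
$$2e\beta^2\le2^u,\qquad J\le B_L\le R,\qquad a\le b,\qquad |S_i|\ge 3(s_0+aJ+1). \tag{1}$$

**Lemma 6.** We have $\binom bd2^d\le2^u$. Moreover, a binary linear code of length $b$, dimension at least $b/2$ and distance at least $d$ can be constructed in $2^{O(u)}$ steps.

*Proof.* Since $b/d\le\beta^2$,
$$2^d\sum_{j\le d}\binom bj\le(2eb/d)^d\le(2e\beta^2)^d .$$
If $u\le\beta$, then $d=1$, and the right side is at most $2^u$ by (1). Otherwise $d\le2u/\beta$, and the same bound follows from $(2e\beta^2)^{2/\beta}\le2$, which holds for $\beta\ge48$.

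Now choose $b$ vectors in $\mathbb F_2^u$ greedily, each different from every sum of fewer than $d$ earlier ones. There are fewer than $2^u$ such sums, so this is possible. Use the vectors as the columns of a parity-check matrix. Any $d$ columns are independent, and the code has dimension at least $b-u\ge b/2$. ∎

We also construct the field $\mathbb K=\mathbb F_{2^a}$ and identify its additive group with $\{0,1\}^a$. The code and the field cost $2^{O(a)}$ steps, which is within the preprocessing bound.

Split each given block into three nearly equal parts.

- Keep the first parts as the blocks.
- Use some of the second parts as extra blocks, with constant factor 1, so that there are exactly $2^L$ blocks.
- Call the variables in the third part of $S_1$ *spare*.

By (1), each block now has at least $s_0$ variables, and there are at least $aJ$ spare variables.

### 2.2 Levels and labels

A *sum of level $i$* is a sum of at most $2^{rB_i}$ terms with respect to $2^{L-i}$ blocks, each of size at least $s_i$. The input $F$ has level 0.

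Fix a level $i<L$ and its blocks. Inside each block choose $b$ disjoint ordered *cells* of $\lfloor s_i/b\rfloor$ variables each. For $v\in[b]$, let $X_{p,v,0}$ be cell $v$ of $S_{2p-1}$, and let $X_{p,v,1}$ be cell $v$ of $S_{2p}$.

The group of *labels* is $\Gamma=(\mathbb K^2)^{B_i}$. Its dimension over $\mathbb F_2$ is $2aB_i=rB_{i+1}/2\le b/2$. Hence there is an injective linear map $E:\Gamma\to\mathbb F_2^b$ into the code of Lemma 6.

For $\gamma\in\Gamma$, let $\pi_\gamma$ be the map on the cube that exchanges the contents of $X_{p,v,0}$ and $X_{p,v,1}$, for every $p$ and every $v$ with $E(\gamma)_v=1$. Since $E$ is linear, $\pi_\gamma\pi_{\gamma'}=\pi_{\gamma+\gamma'}$.

For $0\le j\le B_i$, a *sum of stage $(i,j)$* is an expression
$$F=\sum_\nu G_\nu\circ\pi_{\gamma_\nu}$$
with the following properties:

- each $G_\nu$ is a term for the blocks of level $i$;
- each label $\gamma_\nu$ is zero in its first $j$ coordinates, where a coordinate is an element of $\mathbb K^2$;
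- each label is used by at most $R^j$ summands.

A sum of level $i$, with all labels zero, has stage $(i,B_i)$. A sum of stage $(i,j)$ has at most $R^j2^{2a(B_i-j)}\le2^{2aB_i}$ summands.

The construction recurses along the sequence
$$(0,B_0),\dots,(0,0),\ (1,B_1),\dots,(1,0),\ \dots,\ (L-1,0),\ \text{level }L .$$
There are $J$ transitions. Each fixes at most $a$ spare variables and no other variables, so the spare variables never run out.

### 2.3 Averaging: from stage $(i,j)$ to stage $(i,j-1)$

Let $F$ have stage $(i,j)$ with $j\ge1$. Fix a set $\Lambda\subseteq\mathbb K$ of size $R$. Split the summands as $F=\sum_{\ell\in\Lambda}F_\ell$, so that each label is used at most $R^{j-1}$ times within each $F_\ell$.

Choose $a$ spare variables, and let $t(x)\in\mathbb K$ be their value at the point $x$. For $\delta\in\mathbb K$, let $\sigma_\delta$ add $\delta$ to these variables. This map commutes with every $\pi_\gamma$. If $G$ is a term, then so is $G\circ\sigma_\delta$.

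Let $e_{\ell,\delta}\in\Gamma$ have the pair $(\delta,\ell\delta)$ in coordinate $j$ and zero elsewhere. Define
$$\theta_{\ell,\delta}=\sigma_\delta\,\pi_{e_{\ell,\delta}},\qquad 
\Sigma_\ell=\sum_{\delta\in\mathbb K}F_\ell\circ\theta_{\ell,\delta},\qquad 
F'=\sum_{\ell\in\Lambda}\ \sum_{\delta\ne0}F_\ell\circ\theta_{\ell,\delta}.$$
For fixed $\ell$, the map $\delta\mapsto\theta_{\ell,\delta}$ is an action of the additive group of $\mathbb K$. So $\Sigma_\ell$ is invariant under every $\theta_{\ell,\delta}$. Since $F=\sum_\ell\Sigma_\ell-F'$, we obtain
$$F(x)=\sum_{\ell\in\Lambda}\Sigma_\ell\big(\theta_{\ell,t(x)}\,x\big)-F'(x). \tag{2}$$
Each point $\theta_{\ell,t(x)}x$ lies in the subcube $t=0$.

We claim that $F'$ and all the restrictions $\Sigma_\ell|_{t=0}$ have stage $(i,j-1)$. A summand of $F_\ell$ is transformed as
$$(G\circ\pi_\gamma)\circ\theta_{\ell,\delta}=(G\circ\sigma_\delta)\circ\pi_{\gamma+e_{\ell,\delta}} .$$
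The new label is zero in its first $j-1$ coordinates. Since $\gamma$ is zero in coordinate $j$, the new label determines $\gamma$, $\delta$ and $\ell\delta$. In $\Sigma_\ell$ the value of $\ell$ is fixed. In $F'$ we have $\delta\ne0$, so the new label also determines $\ell$. In both cases each label is used at most $R^{j-1}$ times. Finally, fixing $t=0$ preserves terms and commutes with the maps $\pi_\gamma$. This proves the claim.

*Preprocessing.* Recursively build the data structure for $F'$. For each $\ell$, recursively build the data structure for $\Sigma_\ell|_{t=0}$, query it at every point of the subcube, and store the resulting table.

*Query.* Use (2). This takes $R$ table lookups and one query to $F'$.

### 2.4 Merging: from stage $(i,0)$ to level $i+1$

Now the labels $\gamma_\nu$ are distinct. Write $G_\nu=\prod_p f_{\nu,2p-1}f_{\nu,2p}$, and set
$$U_\nu=\prod_p f_{\nu,2p-1}\circ\pi_{\gamma_\nu},\qquad V_\nu=\prod_p f_{\nu,2p}\circ\pi_{\gamma_\nu}.$$
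Then
$$F=\Big(\sum_\nu U_\nu\Big)\Big(\sum_\nu V_\nu\Big)-\sum_{\nu\ne\mu}U_\nu V_\mu . \tag{3}$$
By the definition of $\pi_\gamma$, for every $p$ and $v$,
$$f_{\nu,2p-1}\circ\pi_{\gamma_\nu}\ \text{ ignores }\ X_{p,v,E(\gamma_\nu)_v},\qquad 
f_{\nu,2p}\circ\pi_{\gamma_\nu}\ \text{ ignores }\ X_{p,v,1-E(\gamma_\nu)_v}. \tag{4}$$

A *type* is a pair $(I,z)$ with $I\subseteq[b]$, $|I|=d$ and $z\in\{0,1\}^I$. By Lemma 6 there are at most $2^u$ types. A type defines $2^{L-i-1}$ disjoint blocks
$$S'_p=\bigcup_{v\in I}X_{p,v,z_v},\qquad |S'_p|=d\lfloor s_i/b\rfloor\ge \frac{s_i}{2\beta^2}=s_{i+1}.$$

Every summand of the three sums in (3) is a term for the blocks of some type.

- For $U_\nu$, take any $I$, and take $z=E(\gamma_\nu)|_I$.
- For $V_\nu$, take any $I$, and let $z$ be the complement of $E(\gamma_\nu)|_I$.
- For $U_\nu V_\mu$ with $\nu\ne\mu$, let $I$ consist of $d$ positions where $E(\gamma_\nu)$ and $E(\gamma_\mu)$ differ, and take $z=E(\gamma_\nu)|_I$. By (4), both $f_{\nu,2p-1}\circ\pi_{\gamma_\nu}$ and $f_{\mu,2p}\circ\pi_{\gamma_\mu}$ ignore $S'_p$. Their product is the $p$-th factor of the new term.

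Each of the three sums has at most $|\Gamma|^2=2^{4aB_i}=2^{rB_{i+1}}$ summands. Grouping summands by type therefore gives at most $M=3\cdot2^u$ sums of level $i+1$. Note that $M^L\le R$.

*Preprocessing.* Recursively build the data structures for these sums.

*Query.* Query each of them once and combine the answers by (3).

### 2.5 Level $L$

A sum of level $L$ has at most $2^b$ terms, and all of them ignore the same block of at least $2b$ variables. We tabulate it by direct evaluation. If it has $m'$ variables, this takes at most $2^{m'-2b}\cdot2^b\le2^{m'-a}$ steps. A query is one table lookup.

### 2.6 Cost

Terms are stored symbolically. A factor of level $i$ is a product of at most $2^i$ original factors, in each of which every argument has been replaced by a variable, a negated variable or a constant. So a term can be written down or evaluated in one step.

One transition writes $O(2^b)$ terms. Every sum in the recursion has $m'\ge2b$ variables, so this takes $O(2^{m'-a})$ steps. We absorb the constant into the definition of a step.

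At a given point of the sequence, let $Q$ bound the query cost, and let $P\cdot2^{m'}$ bound the preprocessing cost for a sum on $m'$ variables. Let $Q'$ and $P'$ be the corresponding bounds at the next point. The construction gives the following.

| | Query cost $Q$ | Relative preprocessing cost $P$ |
|---|---|---|
| Averaging | $Q'+R+1$ | $P'+R2^{-a}(P'+Q')+2^{-a}$ |
| Merging | $M(Q'+1)$ | $MP'+2^{-a}$ |
| Level $L$ | $1$ | $2^{-a}$ |

There are $J$ transitions, of which $L$ are merging steps. Hence every query cost is at most
$$Q_{\max}=M^L\big(1+J(R+1)\big)=O(JR^2).$$
By (1) we have $JR\le2^a$, so $(1+R2^{-a})^J\le e$. Thus at level 0,
$$P\le e\,M^L(J+1)(RQ_{\max}+1)\,2^{-a}=O(J^2R^42^{-a})=O(J^2\,2^{-\lambda r}).$$
Since $J\le m$, the factors $O(J)$ and $O(J^2)$ are absorbed into the definition of a step. This proves Theorem 5. ∎

## 3. Counting and exact weights

### 3.1 Proof of Theorem 1

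If $\varepsilon_ks\le1$, use exhaustive search. Otherwise put
$$s'=\lfloor s/(k+1)\rfloor,\qquad L=\lceil\log k\rceil,\qquad r=\lfloor s'/3^{CL^2}\rfloor .$$
For $c$ large, $s>1/\varepsilon_k$ implies $r\ge\max(\varepsilon_ks,\,2CL^2)$.

Greedily choose disjoint sets $S_1,\dots,S_k$ of size $s'$ such that $f_i$ ignores $S_i$. Choose a further disjoint set $Z$ of $3r\le s'$ variables. On the remaining $m=n-3r$ variables, define
$$F(y)=\sum_{z\in\{0,1\}^Z}\ \prod_i f_i(y,z).$$
This is a sum of $2^{3r}$ terms. Apply Theorem 5 with $\lambda=3$, query every $y$, and add the answers. The cost is $O(2^{n-3r}\cdot2^{2r})=O(2^{n-r})$ steps. ∎

**Corollary 7.** Let $P$ be an integer polynomial of degree at most $k$ in $n$ variables, where $1\le k<n$, whose coefficients have absolute values summing to at most $W$. The number of points of $\{0,1\}^n$ at which $P$ takes each value can be computed in time $2^{n-\varepsilon_{k+1}\lfloor n/(k+1)\rfloor}\,\mathrm{poly}(n,W)$.

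*Proof.* Split the variables into $k+1$ nearly equal blocks. Every monomial ignores some block, so $P=\sum_iP_i$ where $P_i$ ignores block $i$. Apply Theorem 1 to the functions $Y^{P_i(x)}$ in the ring $\mathbb Z[Y]/(2^{n+1},\,Y^{2W+1}-1)$. The coefficients of the result are the required counts. ∎

### 3.2 Exact weights

We use a standard identity. Let $q$ be prime and let $\zeta$ generate $\mathbb F_q^\times$. For $0\le v,v'\le q-2$, the sum $-\sum_{j=0}^{q-2}\zeta^{j(v-v')}$ is 1 if $v=v'$ and 0 otherwise. Hence every function $\phi:\{0,\dots,q-2\}\to\mathbb F_q$ can be written as
$$\phi(v)=\sum_{j=0}^{q-2}\alpha_j\,\zeta^{jv}, \tag{5}$$
with coefficients computable in time $\mathrm{poly}(q)$.

**Lemma 8.** Fix $h\ge2$. For $x\in[n]^h$ and $z\in[n]$, let $w_1(x,z),\dots,w_h(x,z)$ be integers in $[-W,W]$ or $\infty$, where $w_i$ does not depend on $x_i$. Put $w=\sum_iw_i$. Each of the following tasks can be done deterministically in time $\tilde O(n^{h+1-\varepsilon_h})$.

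1. Given integer targets $\tau(x)$ of absolute value $O(W)$, find for every $x$ some $z$ with $w(x,z)=\tau(x)$, or report that there is none.
2. Find for every $x$ some $z$ minimizing $w(x,z)$.

The proof follows the usual hashing reduction from exact weights to selected entries (see [AV26]). The deterministic choice of modulus follows the idea of [CH20, FKP24].

*Proof.* Assume that $n$ is a large power of two, and view each $x_i$ as a block of $\log n$ bits. Put $L=\lceil\log h\rceil$ and $r=\lfloor(\log n)/10^{CL^2}\rfloor$. Partition the values of $z$ into groups of size $g=2^{4r}$. Fix a prime $q$ with $h2^{5r+6}\le q\le h2^{5r+7}$.

*Counting modulo $M$.* Let $M\le2^{5r+5}$ be a positive integer. For a group $Z$ and a residue $\rho$ modulo $M$, let $N_{Z,\rho}(x)$ be the number of $z\in Z$ for which $w(x,z)$ is finite and congruent to $\rho$.

Let $\bar w_i\in\{0,\dots,M-1\}$ be the residue of $w_i$, so that $\sum_i\bar w_i\le q-2$. Apply (5) to the indicator function of $v\equiv\rho\pmod M$. Over $\mathbb F_q$ this gives
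$$N_{Z,\rho}(x)=\sum_{z\in Z}\sum_{j=0}^{q-2}\alpha_j\prod_{i=1}^h\zeta^{j\bar w_i(x,z)},$$
where a factor is defined to be 0 when $w_i=\infty$. This is a sum of at most $gq\le2^{10r}$ terms. Since $g<q$, its value in $\mathbb F_q$ determines the integer count.

Apply Theorem 5 with $\lambda=10$ to every pair $(Z,\rho)$. Preprocessing takes $M\,n^h2^{-10r}\le n^h$ steps per group. For every $x$ and $Z$, make one query, with $\rho\equiv\tau(x)$. In total we obtain all the counts $N_{Z,\tau(x)}(x)$ in time
$$\tilde O\big((n/g)\,n^h\,2^{2r}\big)=\tilde O(n^{h+1}2^{-2r}). \tag{6}$$

*Choosing $M$.* Call $(x,z)$ *false for $M$* if $w(x,z)-\tau(x)$ is finite, nonzero and divisible by $M$. Start with $M=1$ and repeat the following five times. For every unused prime $p\in[2^r,2^{r+1}]$, use (6) to count the pairs with $w(x,z)\equiv\tau(x)\pmod{Mp}$. Replace $M$ by the product $Mp$ with the smallest count.

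True solutions are counted for every modulus, so this choice minimizes the number of false pairs. There are $\Omega(2^r/r)$ candidate primes, and each false pair remains false for only $O(\log(2W))$ of them. So each repetition multiplies the number of false pairs by $\tilde O(2^{-r})$. The final modulus has $\tilde O(n^{h+1}2^{-5r})$ false pairs, and finding it takes time $\tilde O(n^{h+1}2^{-r})$.

*Finding solutions.* For each $x$, scan the groups with a nonzero count until a true solution is found. Every unsuccessful scan contains a false pair, and there is at most one successful scan for each $x$. The total time is
$$\tilde O\big(g\,(n^h+n^{h+1}2^{-5r})\big)=\tilde O(n^{h+1}2^{-r}).$$
For $c$ large this is $\tilde O(n^{h+1-\varepsilon_h})$, which proves part 1.

*Minimizing.* We use bit scaling, as in [VW09]. Shift the finite weights to be nonnegative, and put $\mu_j(x)=\min_z\sum_i\lfloor w_i(x,z)/2^j\rfloor$. For $j>\log(2W)$ this is 0 or $\infty$, and one call to part 1 decides which. In general,
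$$2\mu_{j+1}(x)\le\mu_j(x)\le2\mu_{j+1}(x)+h .$$
So $h+1$ calls to part 1 determine $\mu_j$ from $\mu_{j+1}$, together with minimizers. ∎

**Proof of Theorem 2.** (a) Put $\kappa=\lfloor k/(h+1)\rfloor$. Choose $h+1$ disjoint groups of $\kappa$ vertices of $H$, and enumerate the images of the remaining vertices. Let $x_1,\dots,x_h,z\in[n^\kappa]$ describe the images of the groups. Give weight $\infty$ to missing edges and to pairs of pattern vertices with equal images.

Each edge or pair involves at most $h$ vertices, so it misses some group. Those that miss the group of $z$ are absorbed into the target $\tau(x)$, and we discard any $x$ for which one of them is infinite. Each of the others is assigned to some $w_i$. Now apply Lemma 8; for minimization, add the absorbed weights back afterwards. The time is $\tilde O(n^{k-(h+1)\kappa}\cdot n^{\kappa(h+1-\varepsilon_h)})$, as claimed.

(b) Deterministic color-coding [AYZ95] reduces the problem to $O(\log n)$ instances in which the pattern vertices have disjoint sets of candidate images. In each instance we minimize a sum of tables of arity at most two.

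Eliminate the variables along an elimination ordering of width $h$. To eliminate $z$, replace all tables containing $z$ by the minimum over $z$ of their sum. The new table involves at most $h$ variables, so every table has arity at most $h$ throughout. If the new table involves fewer than $h$ variables, compute it directly in time $\tilde O(n^h)$. Otherwise it involves variables $x_1,\dots,x_h$, and each table containing $z$ misses some $x_i$. Then part 2 of Lemma 8 applies. The stored minimizers give an optimal copy. ∎

## 4. Lower bounds

We follow Williams's method of deriving lower bounds from algorithms [W14]. We use four published results.

**(F1) Depth reduction** ([BT94]; see [W14, W18] for the algorithmic form). Fix a depth and a modulus. Given a $\mathsf{SYM}\circ\mathsf{ACC}^0$ circuit of size $S$, one can compute in time $2^{\mathrm{polylog}\,S}$ an equivalent $\mathsf{SYM}\circ\mathsf{AND}$ circuit of size $2^{\mathrm{polylog}\,S}$ whose AND gates have fan-in $\mathrm{polylog}\,S$. Symmetric gates are given by their tables of values.

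**(F2) Time hierarchy** [Z83]. There is a unary language $A\in\mathsf{NTIME}[2^n]\setminus\mathsf{NTIME}[2^n/n]$. Nondeterministic Turing machines simulate random-access machines with polylogarithmic overhead [GS89]. So $A$ has no nondeterministic random-access algorithm with running time $2^n/n^{\omega(1)}$.

**(F3) PCPs with projection queries** [BV14]. A *projection* is a map each of whose output bits is an input bit, a negated input bit or a constant. There is a constant $\delta>0$ with the following property. From $1^n$ one can compute in polynomial time a length $N=n+O(\log n)$, polynomially many projections $\rho_j:\{0,1\}^N\to\{0,1\}^N$, and a 3CNF $\Psi$. Say that a proof $\pi:\{0,1\}^N\to\{0,1\}$ is *accepted at $z$* if the bits $\pi(\rho_j(z))$ satisfy $\Psi$. Then:

- if $1^n\in A$, some proof is accepted at every $z$;
- if $1^n\notin A$, every proof is rejected at a fraction at least $\delta$ of the points $z$.

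By padding, we take $N=N(n)$ to be strictly increasing.

**(F4) Easy witnesses** ([IKW02], extended to larger sizes in [W14]). If $\mathsf{NEXP}$ has circuits of quasi-polynomial size, then every $\mathsf{NEXP}$ verifier has, on each yes-instance, a witness that is the truth table of a circuit of quasi-polynomial size.

Define a language $f$ as follows. If $1^n\in A$, then on length $N(n)$ the truth table of $f$ is the lexicographically first proof that is accepted at every $z$. On all other lengths $f$ is zero. This truth table can be found bit by bit with $\mathsf{NP}$ queries of length $2^{O(N)}$, so $f\in\mathsf{E}^{\mathsf{NP}}$.

### 4.1 Proof of Theorem 3

*The algorithm.* Put $r=\lceil\log^2n\rceil$. Take the OR of the $2^{3r}$ restrictions of the circuit obtained by fixing its first $3r$ inputs. The result $D$ is a quasi-polynomial-size circuit of the same kind on $m=n-3r$ inputs. It is satisfiable exactly when the original circuit is.

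Apply (F1) to the top $\mathsf{ACC}^0$ part of $D$, and separately to each symmetric gate together with the circuits below it. Since the negation of a symmetric gate is symmetric, we obtain
$$D(x)=\Phi(F(x)),\qquad F(x)=\sum_\nu\ \prod_{j\in I_\nu}\phi_j(P_j(x)).$$
Here $\Phi$ and the $\phi_j$ are Boolean-valued tables, there are quasi-polynomially many indices $\nu$, and $|I_\nu|\le\mathrm{polylog}\,n$. Each $P_j$ is a sum of quasi-polynomially many ANDs of fan-in less than some $h=\mathrm{polylog}\,n$.

Choose a prime $q=2^{\mathrm{polylog}\,n}$ such that $F$ and all the $P_j$ take values in $\{0,\dots,q-2\}$. Expand every $\phi_j$ by (5) and multiply out. Over $\mathbb F_q$, this writes $F$ as a linear combination of $2^{\mathrm{polylog}\,n}$ functions $\zeta^{P(x)}$, where each $P$ is an integer combination of ANDs of fan-in less than $h$.

Split the $m$ inputs into $h$ nearly equal blocks. Every one of these ANDs ignores some block, so each $\zeta^{P(x)}$ is a term. Its factors can be evaluated in quasi-polynomial time.

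Choose $\lambda=\mathrm{polylog}\,n$ so that $2^{\lambda r}$ exceeds both the number of terms and the time needed to evaluate a factor. Since $L=O(\log\log n)$, for large $n$ we have
$$CL^2\log\lambda=O\big((\log\log n)^3\big)\le r,\qquad \lambda^{CL^2}r=2^{O((\log\log n)^3)}\le\lfloor m/h\rfloor .$$
So Theorem 5 applies. Preprocessing takes time $2^m\,\mathrm{poly}(n)$, including the factor evaluations. Query $F$ at every point and apply $\Phi$. The total time is $2^{m+2r}\,\mathrm{poly}(n)=2^{n-r}\,\mathrm{poly}(n)$.

*The lower bounds.* Suppose that $\mathsf{E}^{\mathsf{NP}}$ or $\mathsf{NEXP}$ has circuits of the stated kind. We claim that whenever $1^n\in A$, some proof accepted at every $z$ has such a circuit, with a fixed depth, modulus and quasi-polynomial size bound.

For $\mathsf{E}^{\mathsf{NP}}$, use the circuits for $f$. For $\mathsf{NEXP}$, (F4) gives a general circuit of quasi-polynomial size for some such proof. The circuit evaluation problem lies in $\mathsf{NEXP}$, so it has circuits of the stated kind. Hardwiring the description of the general circuit proves the claim.

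Now decide $A$ nondeterministically. Guess a circuit of this kind for a proof, and build the circuit that tests, given $z$, whether the proof is rejected at $z$. By (F3) this only adds projections at the inputs and a negated 3CNF at the top, so the new circuit is in the same class. Accept if it is unsatisfiable.

This algorithm is correct by (F3). It runs in time $2^{N-\log^2N}\,\mathrm{poly}(N)=2^n/n^{\omega(1)}$, contradicting (F2). ∎

### 4.2 Proof of Theorem 4

A protocol need not have a short description, but its tables are exponentially smaller than $2^N$, so we can afford to guess them. This idea comes from the construction of rigid matrices by Alman and Chen [AC19].

Suppose that for every large $N$, some $k$, some partition and some protocol for $f$ violate the bound. Put
$$s=\lfloor N/k\rfloor,\qquad d=\lfloor\varepsilon_{3k}s/6\rfloor .$$
Choose $c_0$ small enough that $\varepsilon_{3k}s\ge\sqrt N$ for all large $N$ and all $k$ in the stated range. Let $T$ be the number of clauses of $\Psi$, and put $\eta=\delta/(16T)$.

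Repeat the protocol $O(\log N)$ times to reduce its error to $\eta/2$. If $c_1$ is large enough, the repeated protocol costs at most $d$ bits. By a Chernoff bound and a union bound over inputs, there are $t=\mathrm{poly}(N)$ settings of its coins such that, on every input, at most an $\eta$ fraction of them err. Let $\Pi_1,\dots,\Pi_t$ be the functions computed by these deterministic protocols, and let $\Pi$ be their average. Then $|\Pi-f|\le\eta$ everywhere.

In a deterministic NOF protocol, the indicator of a given transcript is a product $g_1\cdots g_k$ of Boolean functions, where $g_i$ checks the messages of player $i$ and so ignores part $i$. Thus each $\Pi_j$ is a sum of at most $2^d$ such products.

*A nondeterministic algorithm for $A$.* On input $1^n$, put $N=N(n)$. Guess $k$ and the partition. For each $j\le t$, guess the tables of at most $2^d$ products of the above form. Let $\Pi_j$ be their sum, and let $\Pi$ be the average of the $\Pi_j$.

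For a clause $\kappa$ of $\Psi$, define $v_\kappa(z)$ as a product with one factor for each literal. If the literal refers to the projection $\rho$, its factor is $1-\Pi(\rho(z))$ when the literal is positive and $\Pi(\rho(z))$ when it is negative. Accept if both of the following tests pass:
$$\sum_y\Pi_j(y)\big(\Pi_j(y)-1\big)=0\ \text{ for all }j,\qquad\qquad \sum_\kappa\mathbb E_z\,v_\kappa(z)<\delta/8. \tag{7}$$

*Completeness.* If $1^n\in A$, guess the protocols above. The first test passes because each $\Pi_j$ is Boolean. At every $z$, every clause has a literal that is true under the proof $f$, so $v_\kappa(z)\le\eta$. The second sum is therefore at most $T\eta=\delta/16$.

*Soundness.* Each guessed $\Pi_j$ takes nonnegative integer values, so the first test forces it to be Boolean. Hence $0\le\Pi\le1$. Round $\Pi$ to a nearest Boolean proof $\pi$. If $\pi$ violates clause $\kappa$ at $z$, then $v_\kappa(z)\ge1/8$. If $1^n\notin A$, then $\pi$ is rejected at a fraction at least $\delta$ of the points, so the second test fails.

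*Running time.* Guessing takes time $2^{N-s+d}\,\mathrm{poly}(N)$. Expanding (7) gives $2^{3d}\,\mathrm{poly}(N)$ sums over $\{0,1\}^N$, each of a product of at most $3k$ functions of the form $g_i$ or $g_i\circ\rho$.

The function $g_i$ reads at most $N-s$ positions, and each output position of a projection reads at most one variable. So each of these functions ignores a known set of at least $s$ variables. Padding with constant factors, Theorem 1 over $\mathbb Z/2^{N+1}$ computes each sum exactly in time $2^{N-\varepsilon_{3k}s}\,\mathrm{poly}(N)$.

The total time is at most
$$2^{N-\varepsilon_{3k}s/2}\,\mathrm{poly}(N)\le2^{N-\sqrt N/2}\,\mathrm{poly}(N)=2^n/n^{\omega(1)},$$
contradicting (F2). ∎
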